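\documentclass[12pt]{report}
\usepackage{amsmath}
\usepackage{amssymb}
\renewcommand{\thesection}{\arabic{section}}

\begin{document}

\begin{center}
\textbf{\large Schur's Theorem for Difference Sets\\ and the Ramsey Numbers of a Triangle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{\small SCHUR'S THEOREM FOR DIFFERENCE SETS}

Schur [1] showed in 1916 that when $N\geq e\,t!$ and $\{1,\ldots,N\}$ is divided into $t$ classes, one class contains numbers $a$, $b$, $a+b$. Like Sanders' extension to all subset sums [2], this rests on a theorem of Ramsey type, which Greenwood and Gleason [3] put in the following form.

\medskip\noindent
\underline{Theorem 1.}~~~~For every $t$ there is a least integer $R(t)$ such that, however the pairs of a set with $R(t)$ elements are divided into $t$ classes, some class contains a triangle.\footnote{A triangle consists of the three pairs in a $3$-element set. We write $[h]$ for $\{1,\ldots,h\}$ and $\triangle$ for symmetric difference. Logarithms are natural.} Moreover $R(t)\leq e\,t!+1$.

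\medskip
This upper bound has been improved only by a constant factor, and it is an old problem to decide how near it is to the truth (see [4]). For a long time all lower bounds were exponential in $t$. In 2026 OpenAI [5] obtained $R(t)\geq(c\,t^{1/3}/\log t)^t$, the best earlier bound known to us. We raise the exponent from $1/3$ to $1/2$.

\medskip\noindent
\underline{Theorem 2.}~~~~There is a constant $c>0$ such that
$$R(t)>\left(\frac{c\,\sqrt t}{(\log t)^3}\right)^{t}\qquad\mbox{for all } t\geq 2.$$
In particular $R(t)\geq (t!)^{1/2-o(1)}$.

\medskip
The plan of the proof comes from [5]. The underlying set is split repeatedly into blocks, each of which omits certain classes. A pair joining two blocks goes into a class omitted by just one of them, and that class is found by a guessing game between the two members of the pair. The new ingredient is that a guess is not made all at once. It is made step by step as the blocks are split, and may use what the earlier steps have revealed. We arrange the steps so that one player can learn from his errors by the halving algorithm of learning theory (see [7]). The game with $h$ possible answers then needs about $h$ classes instead of about $h^2$. Everything needed is proved below.

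We begin with the arithmetical meaning of the theorem.

\medskip\noindent
\underline{Corollary 2.1.}~~~~Let $J(t)$ be the least $N$ with this property: whenever the positive differences of a set of $N$ integers are divided into $t$ classes, one class contains numbers $a$, $b$, $a+b$. Then $J(t)=R(t)$, and so $J(t)\geq(t!)^{1/2-o(1)}$.

\smallskip\noindent
\underline{Proof.}~~~~Given a division of the differences, put each pair into the class of its difference. A triangle yields $a$, $b$, $a+b$, so $J(t)\leq R(t)$.

Conversely, divide the pairs of $[N]$ into $t$ classes without a triangle. For $i<j$ put $4^j-4^i$ into the class of $\{i,j\}$. Suppose three such differences satisfy
$$(4^j-4^i)+(4^{j'}-4^{i'})=4^{j''}-4^{i''}.$$
Comparing digits in base $4$, the multisets $\{j,j',i''\}$ and $\{i,i',j''\}$ are equal. Since $i''\neq j''$, we may assume by symmetry that $i''=i$. Since $j'\neq i'$, it follows that $j'=j''$ and $j=i'$. The three differences thus come from a triangle and are not in one class. $\Box$

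\medskip
Let $\ell\geq14$ and $u\geq 2^\ell\ell^2$ be integers, and put
$$h=2^\ell,\qquad m=4\ell^2,\qquad p=72\ell^2,\qquad d=12\ell u,\qquad n=\ell pd=864\ell^4u .$$
Note that $p\leq h$. Denote by $T(\ell,u)$ the assertion that the pairs of some set with at least $(h/11)^{nh}$ elements can be divided into $nh$ classes, none containing a triangle.

\medskip\noindent
\underline{Remark.}~~~~Theorem 2 follows if $T(\ell,u)$ holds for all such $\ell$ and $u$.

\smallskip\noindent
\underline{Proof.}~~~~By decreasing $c$ we may suppose that $t$ is large. Let $\ell\geq 14$ be the largest integer with $864\ell^6 4^\ell\leq t$, and let $u=\lfloor t/(864\ell^4h)\rfloor$. Then $u\geq h\ell^2$ and
$$t\geq nh>\frac{tu}{u+1}\geq t\left(1-\frac1\ell\right).$$
Since $(h/11)^{1/\ell}\leq2$, the assertion $T(\ell,u)$ gives $R(t)>(h/22)^t$. By the choice of $\ell$ we have $t<3456(\ell+1)^6h^2$ and $\ell+1\leq\log t$. Hence $h>\sqrt t/(59(\log t)^3)$. $\Box$

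\medskip
From now on $\ell$ and $u$ are fixed. Four lemmas are needed. The first is a version of the saturated matrices used by Alon, Ben-Eliezer, Shangguan and Tamo [6], which also appear in [5].

\medskip\noindent
\underline{Lemma 1.}~~~~There is a function $f:[h]^m\to[h]^d$ such that, for each $v\in[h]^d$, fewer than $h^2$ words $w\in[h]^m$ satisfy $f(w)_i\neq v_i$ for all $i\in[d]$.

\smallskip\noindent
\underline{Proof.}~~~~Choose all the values $f(w)_i$ independently and uniformly in $[h]$. Put $k=2h\ell\leq h^2$, and let $W$ be a set of $k$ words. For a fixed $i$, the probability that $\{f(w)_i:w\in W\}\neq[h]$ is at most
$$h(1-1/h)^k\leq he^{-2\ell}<1/h.$$
So this happens for every $i$ with probability less than $h^{-d}$. There are at most $h^{mk}$ sets $W$, and $mk=8h\ell^3\leq d$. Hence $f$ can be chosen so that every set of $k$ words takes all $h$ values in some coordinate $i$. One of those values is $v_i$. $\Box$

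\medskip
We call the numbers $1,\ldots,hp$ \emph{steps}. The first $p$ steps form round $1$, the next $p$ form round $2$, and so on up to round $h$.

\medskip\noindent
\underline{Lemma 2.}~~~~There are sets $G_1,\ldots,G_{hp}\subseteq[n]$ with the following properties.
\begin{enumerate}
\item[(i)] Each element of $[n]$ belongs to $G_\sigma$ for exactly one step $\sigma$ of each round.
\item[(ii)] If $Z\subseteq G_\sigma$ and $|Z|=d$, then $Z$ has an $m$-subset $B$ such that $|B\cap G_\tau|<2\ell$ for every step $\tau\neq\sigma$.
\end{enumerate}

\noindent
\underline{Proof.}~~~~In each round assign each element of $[n]$ to one of the $p$ steps, independently and uniformly. This gives (i). If $\sigma$ and $\tau$ are in different rounds, then $|G_\sigma\cap G_\tau|\geq u$ with probability at most
$$\binom nu p^{-2u}\leq\left(\frac{en}{up^2}\right)^u=\left(\frac e6\right)^u<2^{-u}.$$
There are fewer than $h^4\leq2^u$ pairs of steps. So we can fix an assignment in which $|G_\sigma\cap G_\tau|<u$ whenever $\sigma\neq\tau$.

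Now let $Z$ be as in (ii), and let $B$ be a uniformly random $m$-subset of $Z$. For $\tau\neq\sigma$, the probability that $|B\cap G_\tau|\geq2\ell$ is at most
$$\binom m{2\ell}\left(\frac ud\right)^{2\ell}\leq\left(\frac{emu}{2\ell d}\right)^{2\ell}=\left(\frac e6\right)^{2\ell}<h^{-2}.$$
There are only $hp\leq h^2$ steps, so some $B$ has the required property. $\Box$

\medskip
Fix such sets $G_\sigma$. Our $nh$ classes will be indexed by the elements of $[n]\times[h]$, which we call \emph{colors}. The $h$ colors in $\{g\}\times[h]$ form \emph{row} $g$.

A \emph{schedule} is a sequence $x=(x_1,\ldots,x_{hp})$ of pairwise disjoint sets of colors, in which $x_\sigma$ consists of one color from each row $g\in G_\sigma$. By (i), a schedule takes one color from every row in every round. Thus each color $\gamma$ lies in exactly one $x_\sigma$. We write $r(x,\gamma)\in[h]$ for the round of that step.

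Two distinct schedules $x,y$ \emph{split} at the first step $\sigma$ with $x_\sigma\neq y_\sigma$. They are \emph{separated} if, at this step, $x_\sigma$ and $y_\sigma$ differ in at least $d$ rows.

\medskip\noindent
\underline{Lemma 3.}~~~~There is a set $S$ of at least $(h/11)^{nh}$ schedules, any two of which are separated.

\smallskip\noindent
\underline{Proof.}~~~~Let $\sigma$ be a step of round $\rho$, and put $q=h-\rho+1$ and $s=|G_\sigma|$. Once $x_1,\ldots,x_{\sigma-1}$ are given, there are $q^s$ choices for $x_\sigma$. At most $2^sq^d$ of them differ from a given choice in fewer than $d$ rows. By the greedy method of Gilbert [8], we can select a nonempty family of at least $2^{-s}q^{s-d}$ choices, any two differing in at least $d$ rows.

Make such a selection for every $\sigma$ and every $x_1,\ldots,x_{\sigma-1}$. Let $S$ consist of the schedules which make a selected choice at every step. Any two of these are separated. The product of our lower bounds over the $p$ steps of round $\rho$ is
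$$2^{-n}q^{n-pd}=\left(\frac{q}{2q^{1/\ell}}\right)^n\geq\left(\frac q4\right)^n,$$
because $q\leq2^\ell$. Therefore $|S|\geq(h!/4^h)^n\geq(h/(4e))^{nh}\geq(h/11)^{nh}$. $\Box$

\medskip
A \emph{forecast} for a color $\gamma$ is a function $\varphi$ assigning $0$ or $1$ to every finite sequence of sets of colors. It \emph{errs} on the schedule $y$ at step $\tau$ if either
\begin{center}
$\varphi(y_1,\ldots,y_{\tau-1})=1$ and $\gamma\notin y_\tau$,\qquad or\qquad $\varphi(y_1,\ldots,y_{\tau-1})=0$ and $\gamma\in y_\tau$.
\end{center}
It is \emph{right} on $y$ if it errs at no step. Two facts will be used. In both, $y$ and $z$ are schedules which split at $\tau$.
\begin{enumerate}
\item[$F_1$]~~If $\gamma\in y_\tau\triangle z_\tau$, then $\gamma\notin y_\sigma$ for all $\sigma<\tau$.
\item[$F_2$]~~If one forecast for $\gamma$ is right on both $y$ and $z$, then $\gamma\notin y_\tau\triangle z_\tau$.
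\end{enumerate}
The first holds because $y_\sigma=z_\sigma$ and a schedule takes each color only once. The second holds because at step $\tau$ the forecast is given the same sequence by $y$ and by $z$.

A \emph{$\sigma$-block} is a nonempty set consisting of all schedules with prescribed first $\sigma$ terms. Two distinct $\sigma$-blocks are \emph{neighbors} if their first $\sigma-1$ terms agree. The next lemma is the main step.

\medskip\noindent
\underline{Lemma 4.}~~~~Let $U$ and $V$ be neighboring $\sigma$-blocks whose $\sigma$th terms, $P$ and $Q$ respectively, differ in at least $d$ rows. Then one can choose
\begin{center}
a forecast $\varphi_{x,V,\gamma}$ for $\gamma$, for each $x\in U$ and $\gamma\in P\setminus Q$,\\[2pt]
a forecast $\varphi_{y,U,\gamma}$ for $\gamma$, for each $y\in V$ and $\gamma\in Q\setminus P$,
\end{center}
so that the following holds for all $x\in U$ and $y\in V$: either some $\varphi_{x,V,\gamma}$ is right on $y$, or some $\varphi_{y,U,\gamma}$ is right on $x$.

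\smallskip\noindent
\underline{Proof.}~~~~Let $Z\subseteq G_\sigma$ be a set of $d$ rows in which $P$ and $Q$ differ, and take $B\subseteq Z$ from Lemma 2. Let $\alpha_1,\ldots,\alpha_d$ be the colors of $P$ in the rows of $Z$, and let $\beta_1,\ldots,\beta_m$ be the colors of $Q$ in the rows of $B$. Then $\alpha_i\in P\setminus Q$ and $\beta_j\in Q\setminus P$. The forecasts for all other colors may be arbitrary.

For $x\in U$ put
$$w(x)=\bigl(r(x,\beta_1),\ldots,r(x,\beta_m)\bigr)\in[h]^m .$$
With $f$ as in Lemma 1, let $\varphi_{x,V,\alpha_i}$ predict that $\alpha_i$ is taken in round $f(w(x))_i$. That is, it has the value $1$ just at the step $\tau$ of that round for which $G_\tau$ contains the row of $\alpha_i$. This forecast is right on $y$ exactly when $r(y,\alpha_i)=f(w(x))_i$.

For $y\in V$ define the list
$$L(y)=\bigl\{w(x'):\ x'\in U\ \mbox{ and }\ f(w(x'))_i\neq r(y,\alpha_i)\mbox{ for all }i\in[d]\bigr\}.$$
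By Lemma 1, $|L(y)|<h^2=2^{2\ell}$.

For a word $w\in[h]^m$ and a step $\tau$, let $w[\tau]$ be the set of those $\beta_j$ for which $\tau$ is in round $w_j$ and $G_\tau$ contains the row of $\beta_j$. Writing $C=\{\beta_1,\ldots,\beta_m\}$, we have
\begin{equation*}
w(x)[\tau]=x_\tau\cap C\qquad\mbox{for all } x\in U \mbox{ and all } \tau. \tag{$*$}
\end{equation*}
We now define the forecasts of $y$. Given sets $x_1,\ldots,x_{\tau-1}$, let
$$L_\tau=\bigl\{w\in L(y):\ w[\nu]=x_\nu\cap C\mbox{ for all }\nu<\tau\bigr\}.$$
Put $\varphi_{y,U,\beta_j}(x_1,\ldots,x_{\tau-1})=1$ if more than half of the words $w\in L_\tau$ have $\beta_j\in w[\tau]$, and put it equal to $0$ otherwise.

Let $x\in U$ and $y\in V$, and suppose that no $\varphi_{x,V,\alpha_i}$ is right on $y$. Then $w(x)\in L(y)$. Form the sets $L_1\supseteq L_2\supseteq\cdots\supseteq L_{hp+1}$ from the terms of $x$. By $(*)$ they all contain $w(x)$.

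Call a step $\tau$ \emph{bad} if at least one of the $m$ forecasts $\varphi_{y,U,\beta_j}$ errs on $x$ at $\tau$. In that case at least half of the words of $L_\tau$ disagree with $x_\tau$ about $\beta_j$, so $|L_{\tau+1}|\leq|L_\tau|/2$. Since $|L_1|<2^{2\ell}$ and $L_{hp+1}$ is nonempty, there are fewer than $2\ell$ bad steps.

No step $\tau\leq\sigma$ is bad. Indeed, every word of $L(y)$ is $w(x')$ for some $x'\in U$, and $x'_\tau=x_\tau$, so by $(*)$ all the words agree with $x$ at $\tau$.

Let $\tau>\sigma$. If the row of $\beta_j$ is not in $G_\tau$, then $\beta_j$ is neither in $x_\tau$ nor in any $w[\tau]$, and the forecast for $\beta_j$ does not err at $\tau$. Hence at most $|B\cap G_\tau|<2\ell$ forecasts err at $\tau$.

Altogether fewer than $2\ell\cdot2\ell=m$ of the $m$ forecasts err at any step. One of them is therefore right on $x$. $\Box$

\medskip
Theorem 2 can now be deduced.

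\smallskip\noindent
\underline{Proof.}~~~~By the Remark it is enough to prove $T(\ell,u)$. Take $S$ from Lemma 3. For each unordered pair of neighboring blocks to which Lemma 4 applies, fix forecasts as in that lemma.

Let $x,y\in S$ split at $\sigma$, and let $U\ni x$ and $V\ni y$ be their $\sigma$-blocks. Since $x$ and $y$ are separated, Lemma 4 supplies a color $\gamma$ such that either
\begin{center}
$\gamma\in x_\sigma\setminus y_\sigma$ and $\varphi_{x,V,\gamma}$ is right on $y$,\quad or\\[2pt]
$\gamma\in y_\sigma\setminus x_\sigma$ and $\varphi_{y,U,\gamma}$ is right on $x$.
\end{center}
Choose one such $\gamma$ and put $\{x,y\}$ into the class $A_\gamma$. This divides the pairs of $S$ into $nh$ classes.

Suppose that $A_\gamma$ contains a triangle on $x,y,z$. Let $\sigma$ be the first step at which $x_\sigma,y_\sigma,z_\sigma$ are not all equal.

If these three sets are distinct, then all three pairs split at $\sigma$. So $\gamma$ belongs to exactly one of any two of the three sets, which is impossible.

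Otherwise we may assume $x_\sigma\neq y_\sigma=z_\sigma$. Then $y$ and $z$ lie in one $\sigma$-block $V$ and split at some $\tau>\sigma$. Because $\{y,z\}\in A_\gamma$, we have $\gamma\in y_\tau\triangle z_\tau$. By $F_1$, $\gamma\notin y_\sigma=z_\sigma$. Hence $\{x,y\}$ and $\{x,z\}$ were both put into $A_\gamma$ by the first of the two alternatives. This means that the single forecast $\varphi_{x,V,\gamma}$ is right on both $y$ and $z$, contradicting $F_2$. $\Box$

\section{\small FURTHER GENERALIZATIONS}

Two strengthenings suggest themselves. The first would make Lemma 3 unnecessary, and if it held with a single row it would give $R(t)>t!$. The second would return us to Schur's original setting.

\medskip\noindent
\underline{Lemma $4^\prime$.}~~~~The conclusion of Lemma 4 holds for all neighboring blocks, however few the rows in which $P$ and $Q$ differ.

\medskip\noindent
\underline{Theorem $2^\prime$.}~~~~For some $c>0$ and all large $t$, the positive integers up to $t^{ct}$ can be divided into $t$ classes, none containing numbers $a$, $b$, $a+b$.

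\medskip
Lemma $4^\prime$ is false. Take any $n$, any $h\geq4$, and any sets $G_\sigma$ satisfying (i). Let $\sigma$ be a step of the first round, and let $P$ and $Q$ differ in exactly $k$ rows. Fix $\gamma\in P\setminus Q$. Call two members of $V$ equivalent if they agree in every row except that of $\gamma$, and take the other colors of that row in the same order. Each equivalence class has $h-1$ members, one for each value $2,\ldots,h$ of $r(y,\gamma)$. Two equivalent schedules split at the step where the earlier of them takes $\gamma$. By $F_2$, a forecast for $\gamma$ is right on at most $|V|/(h-1)$ members of $V$. The same is true with $U$ and $V$ interchanged. So the forecasts can serve at most $2k|U||V|/(h-1)$ pairs, and the conclusion of Lemma 4 requires $k\geq(h-1)/2$.

With $u=h\ell^2$, Lemma 4 uses $d=12h\ell^3$ rows, so it is best possible apart from the logarithmic factor. Moreover, any use of such a lemma in the first round needs $n\geq(h-1)/2$. With $t=nh$ there are then only $(h!)^n\leq(\sqrt{2t}+1)^t$ schedules in all. No choice of parameters in our argument can therefore pass the exponent $1/2$.

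This says nothing about other constructions. What has been proved is
$$\frac12\leq\liminf_{t\to\infty}\frac{\log R(t)}{t\log t}\leq\limsup_{t\to\infty}\frac{\log R(t)}{t\log t}\leq1,$$
and we have not closed this gap. Nor have we decided Theorem $2^\prime$. The integers in Corollary 2.1 are very sparse, and for intervals the lower bounds known to us are still exponential (see [9]).

\bigskip
\begin{center}
BIBLIOGRAPHY
\end{center}
\begin{enumerate}
\item I. Schur, \"Uber die Kongruenz $x^m+y^m\equiv z^m \pmod p$, Jahresber. Deutsch. Math.-Verein. 25 (1916), pp. 114--117.
\item J. H. Sanders, A generalization of Schur's theorem, arXiv preprint, December 2017.
\item R. E. Greenwood and A. M. Gleason, Combinatorial relations and chromatic graphs, Canad. J. Math. 7 (1955), pp. 1--7.
\item R. Morris, Some recent results in Ramsey theory, arXiv:2601.05221.
\item OpenAI, Ten advances in mathematics and theoretical computer science (2026), chapter on multicolor Ramsey numbers.
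\item N. Alon, O. Ben-Eliezer, C. Shangguan and I. Tamo, The hat guessing number of graphs, J. Combin. Theory Ser. B 144 (2020), pp. 119--149.
\item N. Littlestone, Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm, Machine Learning 2 (1988), pp. 285--318.
\item E. N. Gilbert, A comparison of signalling alphabets, Bell System Tech. J. 31 (1952), pp. 504--522.
\item R. Ageron, P. Casteras, T. Pellerin, Y. Portella, A. Rimmel and J. Tomasik, New lower bounds for Schur and weak Schur numbers, arXiv:2112.03175.
\end{enumerate}

\end{document}
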